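# Critical first-passage percolation in every dimension: between log log n and log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each edge of $\mathbb Z^d$ passage time $0$ with probability $p_c$, and $1$ otherwise. We prove that for every $d\ge2$ the time needed to travel distance $n$ lies between $c\log\log n$ and $C\log n$. Neither order can be improved in this generality: the upper one is attained for $d=2$, and we show that for $d\ge11$ the time is $\log_2\log n+O(1)$ almost surely. The upper bound follows from a Poisson domination valid on every graph. The lower bound follows from a theorem that critical annuli of polynomial aspect ratio are blocked with uniformly positive probability. That theorem also bounds the critical one-arm probability by $C(\log n)^{-c}$ in every dimension.

## 1. Introduction

Consider Bernoulli bond percolation on $\mathbb Z^d$, at $p=p_c$ unless stated otherwise. The passage time $T(A,B)$ is the least number of closed edges on a path from $A$ to $B$. Write $|x|$ for the sup norm, $\Lambda_n(x)=\{y:|y-x|\le n\}$, $\partial\Lambda_n(x)=\{y:|y-x|=n\}$ and $\Lambda_n=\Lambda_n(0)$.

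### Previous results

In the plane, Chayes, Chayes and Durrett [CCD] proved $ET(0,x)\asymp\log|x|$, and Kesten and Zhang [KZ] proved a central limit theorem. Yao [Y] found the exact constants for the site model on the triangular lattice. General weights are treated in [DLW, DHL]. These proofs all use planar circuits.

For $d\ge3$, the best results I know of are as follows.

* **Upper bound.** L. Chayes [Ch] proved that the passage time over distance $n$ is $n^{o(1)}$. Kesten [K, Remark 3] stated that the argument gives $\exp(C\sqrt{\log n})$. See also [DLW, §1.3].
* **Lower bound.** Divergence of $T(0,\partial\Lambda_n)$ is equivalent to $\theta(p_c)=0$. This was proved for all $d$ in 2026 [Lean, OAI], through an inequality conjectured by Kozma and Nitzan [KN]. The known rate, recorded in [P, §10.1], is $P(0\leftrightarrow\partial\Lambda_n)\le\exp(-c\log^*n)$, where $\log^*$ is the iterated logarithm.

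### New results

**Theorem 1.** Let $d\ge2$. There are $c,C\in(0,\infty)$ such that for all large $n$ and all $x\in\partial\Lambda_n$,
$$c\log\log n\le ET(0,\partial\Lambda_n)\le ET(0,x)\le C\log n .$$
Almost surely, the same inequalities hold without expectations for all sufficiently large $n$.

The lower order is attained in high dimensions. There we obtain a lattice counterpart of Bramson's theorem on branching random walk [Br].

**Theorem 2.** Let $d\ge11$. Almost surely,
$$\sup_{n\ge2}\big|T(0,\partial\Lambda_n)-\log_2\log n\big|<\infty .$$
Moreover, the family $\big(T(0,x)-2\log_2\log|x|\big)_{|x|\ge2}$ is tight.

The two halves of Theorem 1 come from the next two theorems.

**Theorem 3.** Consider independent bond percolation with arbitrary edge probabilities on a countable, locally finite graph. If $h=P(A\leftrightarrow B)>0$, then $T(A,B)$ is stochastically dominated by a Poisson variable of mean $\log(1/h)$. In particular,
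$$ET(A,B)\le-\log P(A\leftrightarrow B).$$

For example, when $p<p_c$ the time constant on $\mathbb Z^d$ is at most the inverse correlation length, in every direction.

**Theorem 4.** Let $d\ge2$. There are an integer $K\ge2$ and $c>0$ such that
$$P(\Lambda_m\leftrightarrow\partial\Lambda_{m^K})\le1-c\qquad\text{for all }m\ge2 .$$

**Corollary 5.** For every $d\ge2$, $n\ge2$ and $p>p_c$,
$$P(0\leftrightarrow\partial\Lambda_n)\le C(\log n)^{-c},\qquad \theta(p)\le C\Big(\log\frac1{p-p_c}\Big)^{-c}.$$

We do not determine the exact order of $T$ for $3\le d\le10$. By Theorem 3, a bound $ET(0,\partial\Lambda_n)\ge c\log n$ in $d=3$ would imply polynomial one-arm decay, which remains open.

## 2. Notation and inputs

Constants $c,C$ depend only on $d$, and $\|\cdot\|$ is the Euclidean norm. An *edge of $X$* has both endpoints in $X$. We write $\mathcal C(A)$ for the set of vertices connected to $A$, $\overline A$ for $A$ together with its neighbours, and $X^{+s}=X+\Lambda_s$.

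Besides the Harris and BK inequalities, we use four results.

**(I1) Gluing.** For independent bond percolation with arbitrary edge probabilities on a finite graph,
$$P(o\leftrightarrow b)\ge P(o\leftrightarrow A)\min_{v\in A}P(v\leftrightarrow b).$$
This was Conjecture 1 of [KN]. It follows from [Lean] and is proved in [OAI]. Further written proofs are in [BR, G, J]. We need it only for Theorem 4, in the following form: for vertex sets $O,A,\Gamma$,
$$P(O\leftrightarrow A,\ O\nleftrightarrow\Gamma)\le\max_{v\in A}P(v\nleftrightarrow\Gamma).\tag{1}$$
To derive (1), join new vertices $o$ and $b$ to $O$ and $\Gamma$ respectively by edges that are always open. The left side of (1) equals $P(o\leftrightarrow A\cup\{b\})-P(o\leftrightarrow b)$. Now apply (I1) to $A\cup\{b\}$.

**(I2) Two arms** (Cerf [Ce], in the form of [DKT, Proposition 1]). Let $U(w;n,n')$ be the event that the configuration restricted to $\Lambda_{n'}(w)$ has two distinct clusters meeting both $\Lambda_n(w)$ and $\partial\Lambda_{n'}(w)$. There is an integer $a=a(d)\ge2$ such that $P(U(w;n,n^a))\le1/n$ for all large $n$.

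**(I3)** For all $k\ge1$, $\sum_{y\in\partial\Lambda_k}P(0\leftrightarrow y\text{ in }\Lambda_k)\ge c$. See [DT].

**(I4) High dimensions.** For $d\ge11$,
$$\tau(x,y):=P(x\leftrightarrow y)\asymp(1+|x-y|)^{2-d},\qquad P(|\mathcal C(0)|\ge t)\le Ct^{-1/2}$$
by [H, FH, BA]. We combine these with the tree-graph inequality [AN], recalled in Section 6.

Part (a) of the next lemma follows Cerf's reflection argument [Ce].

**Lemma 6.** Let $n\ge2$.

(a) For $x,y\in\Lambda_n$, we have $P(x\leftrightarrow y\text{ in }\Lambda_{2n})\ge n^{-C}$.

(b) For every Euclidean unit vector $u\in\mathbb R^d$ there is $y\in\Lambda_{3n}$ with $y\cdot u\ge n$ and
$$P\big(0\leftrightarrow y\text{ in }\Lambda_{4n}\cap\{v:v\cdot u\ge0\}\big)\ge n^{-C}.$$

*Proof.* (a) By (I3) and symmetry, some vertex with first coordinate $k$ is joined to $0$ in $\Lambda_k$ with probability at least $ck^{1-d}$. Reflect in that face and use Harris. Then $0$ is joined to $2ke_1$ in $\Lambda_k\cup\Lambda_k(2ke_1)$ with probability at least $ck^{2-2d}$. Move from $x$ to $y$ one coordinate at a time, using at most one such connection and one extra edge per coordinate. Apply Harris again.

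(b) Choose $y_0\in\Lambda_n$ with $y_0\cdot u\ge n$. An open path from $0$ to $y_0$ in $\Lambda_{2n}$ has a vertex $z$ minimizing $z\cdot u$. By (a), some fixed $z\in\Lambda_{2n}$ with $z\cdot u\le0$ plays this role with probability at least $n^{-C}/|\Lambda_{2n}|$. Translate by $-z$ and take $y=y_0-z$. ∎

## 3. The Poisson bound

Let $W_k=\{v:T(A,v)\le k\}$. Then $W_0=\mathcal C(A)$ and $W_{k+1}=\mathcal C(\overline{W_k})$.

**Lemma 7.** Suppose that $A$ is finite and all clusters are a.s. finite. Let $\mathcal C_0,\mathcal C_1,\dots$ denote clusters in independent configurations $\omega_0,\omega_1,\dots$. Then $(W_k)$ has the law of the process
$$V_0=\mathcal C_0(A),\qquad V_{k+1}=\mathcal C_{k+1}(\overline{V_k}).$$

*Proof.* The event $\{W_0=X_0,\dots,W_k=X_k\}$ depends only on edges with an endpoint in $X_k$. These are edges of $\overline{X_k}$, and $\mathcal C(\overline{X_k})$ does not depend on the edges of $\overline{X_k}$. ∎

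**Proof of Theorem 3.** By exhaustion we may assume that the graph is finite. Fix $B$ and put $h(X)=P(X\leftrightarrow B)$ for deterministic sets $X$. Let $h=h(A)$ and $A'=\overline{\mathcal C(A)}$. Clearly $h(A')\ge h$. We claim that
$$P\big(h(A')\ge u\big)\ge h/u\qquad(h<u\le1).\tag{2}$$

Explore $\mathcal C(A)$ one edge at a time. At each step choose an unrevealed edge $e$ with an endpoint in the set $D$ of vertices already known to be connected to $A$. *Halt*, without revealing $e$, if finding $e$ open would make the conditional probability of $\{A\leftrightarrow B\}$ at least $u$.

The conditional probability of $\{A\leftrightarrow B\}$ is a martingale. It stays below $u$, because a closed edge cannot increase it. If the exploration finishes without halting, the event is decided, so the final value is $0$. Optional stopping gives $h\le u\,P(\text{halt})$.

Suppose that we halt at $e$, and let $D'$ be $D$ together with the endpoints of $e$. Then $A\subset D'\subset A'$. Also, $e$ and all revealed open edges are edges of $D'$. After its last visit to $D'$, an open path from $A$ to $B$ therefore uses only unrevealed edges other than $e$. Hence $u\le h(D')\le h(A')$. This proves (2).

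Now let
$$f_k(u)=u\sum_{j=0}^k\frac{(\log(1/u))^j}{j!},\qquad\text{so that}\qquad f_k'(u)=\frac{(\log(1/u))^k}{k!}.$$
We show by induction on $k$ that $P(T(A,B)\le k)\ge f_k(h(A))$ for every $A$. For $k=0$ this is an equality. By Lemma 7, the induction hypothesis and (2),
$$P(T(A,B)\le k+1)\ge Ef_k(h(A'))\ge f_k(h)+\int_h^1f_k'(u)\frac hu\,du=f_{k+1}(h).$$
Since $k\mapsto f_k(h)$ is the distribution function of the stated Poisson law, the theorem follows. ∎

## 4. Blocking annuli of polynomial aspect ratio

The outline follows Grimmett–Marstrand [GM] and Kozma–Nitzan [KN]. If an annulus is crossed with high probability, clusters can be steered, and this forces percolation below $p_c$. Those arguments rely on fully open seeds and on finite energy, and both have exponential cost.

We instead use seeds of polynomial probability, sought in a sparse random family of balls. The two-arm bound shows that the unsuccessful trials have almost no effect on the successful one.

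Throughout, $m$ is large, $M=m^a$, and
$$Q_w=\{y\in\mathbb Z^d:\|y-w\|\le M^3\}.$$
Let $\partial Q_w$ be the set of vertices of $Q_w$ with a neighbour outside $Q_w$. We use Euclidean balls because they have no corners, so that Lemma 6(b) can be used at every entry point.

### 4.1 Entering a ball

**Lemma 8.** There is an integer $b=b(d)\ge3$ such that the following holds for large $m$. For every $x\in\partial Q_w$ there is $z$ with $\Lambda_M(z)\subset Q_w$ such that, for every $v\in\partial\Lambda_M(z)$, the event
$$F_v=\{x\text{ is joined to }v\text{ in }Q_w\text{ without using an edge of }\Lambda_M(z)\}$$
has probability at least $4M^{-b}$.

*Proof.* Take $w=0$. Obtain $x'$ from $x$ by moving a coordinate of largest modulus one step towards $0$. Since $M^3-1<\|x\|\le M^3$, we have $\|x'\|^2\le M^6-M^3/\sqrt d$.

Put $u=-x'/\|x'\|$ and $H=\{y\in\mathbb R^d:(y-x')\cdot u\ge0\}$. For $y\in H$ we have $\|y\|^2\le\|x'\|^2+\|y-x'\|^2$. Thus $H\cap\Lambda_{40dM}(x')\subset Q_0$ for large $m$. Let $z$ be a lattice point nearest to $x'+20dMu$. Then $\Lambda_{10M}(z)$ lies in $H$ and is disjoint from $\Lambda_{4M}(x')$.

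Let $v'$ be a neighbour of $v$ outside $\Lambda_M(z)$. Each of the following connections has probability at least $M^{-C}$.

1. By Lemma 6(b), $x'$ is joined in $H\cap\Lambda_{4M}(x')$ to a deterministic point $y_1$ at Euclidean distance at least $M$ from $H^c$.
2. By Lemma 6(b) in direction $v'-v$, the vertex $v'$ is joined in $\Lambda_{6M}(z)\setminus\Lambda_M(z)$ to a deterministic point $y_2$ with $2M\le|y_2-z|\le5M$.
3. The points $y_1$ and $y_2$ are joined in $Q_0\setminus\Lambda_M(z)$. To see this, go from $y_1$ straight towards $z$ until reaching the surface of the cube centred at $z$ through $y_2$. Then follow that surface to $y_2$. This curve has length $O(M)$ and stays at Euclidean distance at least $M$ from both $H^c$ and $\Lambda_M(z)$. Apply Lemma 6(a) a bounded number of times along it, with $n=\lfloor M/(4d)\rfloor$, and use Harris.

Add the edges $xx'$ and $vv'$ and apply Harris once more. ∎

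### 4.2 Redirecting a cluster

Set
$$N=M^{b+1},\qquad r=M^{a(b+2)},\qquad R=r^{d+3}.$$
These are fixed powers of $m$. Let $U_w=U(w;M^3,r)$. Since $U_w\subset U(w;M^{b+2},r)$, (I2) gives
$$N\,P(U_w)\le1/M.\tag{3}$$

**Proposition 9.** Let $0<\delta<1/8$ and $m\ge m_0(d,\delta)$. Let $\mathbf P$ be independent bond percolation on a finite subgraph of $\mathbb Z^d$, and let $O,B,\Gamma$ be sets of its vertices. Assume that:

* all lattice edges of $B^{+2R}$ are present and have probability $p_c$, while the other edge probabilities are arbitrary in $[0,1]$;
* $O\cap B^{+2R}=\varnothing$;
* $\mathbf P\big(\Lambda_m(z)\leftrightarrow\Gamma\setminus\Lambda_R(z)\big)\ge1-\delta$ for every $z\in B^{+2R}$.

Then
$$\mathbf P(O\leftrightarrow B,\ O\nleftrightarrow\Gamma^{+R})\le7\sqrt\delta .$$

*Proof.* Write $\eta_w$ for the configuration on the edges of $Q_w$. For $w\in B^{+R}$ and $x\in\partial Q_w$, call a configuration $\eta$ a *seed for $(w,x)$* if
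$$\mathbf P(x\leftrightarrow\Gamma\mid\eta_w=\eta)\ge1-8\delta .$$
This is a deterministic property of the triple $(w,x,\eta)$.

**Step 1: $\eta_w$ is a seed for $(w,x)$ with probability at least $M^{-b}$.**

Take $z$ from Lemma 8, and let $\zeta$ be the configuration in $\Lambda_M(z)$. Call $\zeta$ *good* if $U(z;m,M)$ fails and
$$\mathbf P\big(\Lambda_m(z)\leftrightarrow\Gamma\setminus\Lambda_R(z)\mid\zeta\big)\ge1-4\delta .$$
By (I2) and Markov's inequality, $\zeta$ is good with probability at least $1/2$.

A good $\zeta$ has exactly one cluster crossing from $\Lambda_m(z)$ to $\partial\Lambda_M(z)$. Every open path from $\Lambda_m(z)$ to $\Gamma\setminus\Lambda_R(z)$ starts in this cluster. Choose a vertex $v(\zeta)\in\partial\Lambda_M(z)$ in it. Then $\mathbf P(v(\zeta)\nleftrightarrow\Gamma\mid\zeta)\le4\delta$.

Let $F$ be the event that $\zeta$ is good and $F_{v(\zeta)}$ occurs. It is determined by $\eta_w$. Each $F_v$ is increasing and independent of $\zeta$. Thus $\mathbf P(F)\ge2M^{-b}$, and Harris's inequality, applied conditionally on $\zeta$, gives $\mathbf P(x\nleftrightarrow\Gamma\mid F)\le4\delta$. By Markov's inequality, $\eta_w$ is a seed with conditional probability at least $1/2$ given $F$.

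**Step 2: trials in a separated family of balls.**

Fix a deterministic set $S\subset B^{+R}$ whose points are more than $3r$ apart. The boxes $\Lambda_r(w)$, $w\in S$, are then disjoint and lie in $B^{+2R}$. In Steps 2–4 we prove
$$\mathbf P\big(|\mathcal C(O)\cap S|\ge N,\ O\nleftrightarrow\Gamma^{+R}\big)\le6\sqrt\delta+e^{-M}.\tag{4}$$

First reveal every edge that is not an edge of a ball $Q_w$, $w\in S$. At trial $i$, choose by a fixed rule an unrevealed ball $Q_{w_i}$ and a vertex $x_i\in\partial Q_{w_i}$ joined to $O$ by revealed open edges. Then reveal $\eta_{w_i}$. Continue as long as such a choice exists.

Every ball meeting $\mathcal C(O)$ is eventually revealed. Otherwise, follow an open path from $O$ until it first meets an unrevealed ball; this supplies another trial. Given the past, each $\eta_{w_i}$ has its original law.

Let $I$ be the first $i$ for which $\eta_{w_i}$ is a seed for $(w_i,x_i)$, with $I=\infty$ if there is none. By Step 1,
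$$\mathbf P\big(|\mathcal C(O)\cap S|\ge N,\ I>N\big)\le(1-M^{-b})^N\le e^{-M}.\tag{5}$$

**Step 3: the unsuccessful trials do not spoil the seed.**

Let $\xi=(\eta_w)_{w\in S}$. Define the deterministic functions
$$g(x,\xi)=\mathbf P(x\nleftrightarrow\Gamma^{+R}\mid\xi),\qquad \kappa_w(\eta)=\mathbf P(U_w\mid\eta_w=\eta).$$
Let $\mathcal H$ be the history up to and including trial $I$. We claim that on $\{I\le N\}$,
$$\mathbf E[g(x_I,\xi)\mid\mathcal H]\le8\delta+\sum_{i<I}\kappa_{w_i}(\eta_{w_i}).\tag{6}$$

Fix the history. Let $\omega'$ equal the revealed configuration on $Q_{w_I}$ and be freshly sampled on *all* other edges. Obtain $\omega''$ from $\omega'$ by inserting the revealed configurations on $Q_{w_i}$ for $i<I$.

The unrevealed balls have their original law given $\mathcal H$, and $g$ averages over all edges outside the balls. So the left side of (6) is the probability that $x_I\nleftrightarrow\Gamma^{+R}$ in $\omega''$.

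By the definition of a seed, $x_I\leftrightarrow\Gamma$ in $\omega'$ with probability at least $1-8\delta$. Since the boxes are disjoint, $U_{w_i}$ occurs in $\omega''$ with probability $\kappa_{w_i}(\eta_{w_i})$. It therefore suffices to prove the following deterministic statement:

> If $x_I\leftrightarrow\Gamma$ in $\omega'$ and no $U_{w_i}$ with $i<I$ occurs in $\omega''$, then $x_I\leftrightarrow\Gamma^{+R}$ in $\omega''$.

Take an $\omega'$-open path from $x_I$ to $\Gamma$. It starts outside all the boxes $\Lambda_r(w_i)$, $i<I$. If it ends in one of them, truncate it at its last entrance into that box. Its endpoint is then within $2r\le R$ of $\Gamma$.

Every maximal segment of the path inside a box $\Lambda_r(w_i)$, $i<I$, now has both ends on $\partial\Lambda_r(w_i)$. If the segment avoids $Q_{w_i}$, it is $\omega''$-open. Otherwise, its parts before the first visit and after the last visit to $Q_{w_i}$ are $\omega''$-open crossings between $\Lambda_{M^3}(w_i)$ and $\partial\Lambda_r(w_i)$. As $U_{w_i}$ fails, they lie in the same $\omega''$-cluster. In both cases the ends of the segment are connected in $\omega''$. The rest of the path is unchanged. This proves (6).

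**Step 4: gluing.**

Each trial reveals a configuration with its original law. By (3), the sum of $\kappa_{w_i}(\eta_{w_i})$ over the trials with $i\le N$ therefore has expectation at most $1/M$. Hence, for large $m$,
$$\mathbf E[g(x_I,\xi);\,I\le N]\le9\delta .$$
Let $A_\xi=\{x:g(x,\xi)\le3\sqrt\delta\}$. Since $x_I\in\mathcal C(O)$, Markov's inequality gives
$$\mathbf P(I\le N,\ O\nleftrightarrow A_\xi)\le3\sqrt\delta .$$
Conditionally on $\xi$, the edges are independent and $A_\xi$ is deterministic. So (1) gives
$$\mathbf P(O\leftrightarrow A_\xi,\ O\nleftrightarrow\Gamma^{+R})\le3\sqrt\delta .$$
Together with (5), these two bounds prove (4).

**Step 5: choosing $S$ at random.**

Independently of the percolation, mark each vertex of $\mathbb Z^d$ independently with probability $1/|\Lambda_{3r}|$. Let $S$ consist of the marked $w\in B^{+R}$ with no other mark in $\Lambda_{3r}(w)$. Each $w\in B^{+R}$ lies in $S$ with probability at least $cr^{-d}$. These events are independent for points more than $6r$ apart.

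Fix a configuration with $O\leftrightarrow B$. For each integer $0\le j\le R/(7r)$, the set $\mathcal C(O)$ contains a vertex at distance exactly $7rj$ from $B$. Thus $|\mathcal C(O)\cap S|$ dominates a binomial variable with mean at least $cR/r^{d+1}=cr^2$. Since $N\le r$, Chebyshev's inequality shows that $|\mathcal C(O)\cap S|<N$ with probability at most $Cr^{-2}$.

Averaging (4) over $S$ bounds the probability in the proposition by $6\sqrt\delta+e^{-M}+Cr^{-2}$. This is at most $7\sqrt\delta$ for large $m$. ∎

### 4.3 Proof of Theorem 4

Fix $\varepsilon>0$ with
$$\sum_{n\ge4}n3^n(2\varepsilon)^{n/16}\le\tfrac14,\tag{7}$$
and then $\delta\in(0,1/8)$ with $140d\sqrt\delta\le\varepsilon$. Let $m\ge m_0(d,\delta)$ and $\ell=6dR$. We show that
$$P(\Lambda_m\leftrightarrow\partial\Lambda_{5\ell})\le1-\delta^{d2^d}.\tag{8}$$
Since $\ell$ is polynomial in $m$, this proves the theorem for $m\ge m_0$. Increasing $K$ covers $2\le m<m_0$.

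Suppose that (8) fails. Divide each face of a cube into $2^{d-1}$ closed orthants, giving $d2^d$ symmetric pieces. Apply Harris to the events that these pieces are not reached. For $s\in\{\ell,5\ell\}$ and every piece $\Phi$ of $\partial\Lambda_s$, we get
$$P(\Lambda_m\leftrightarrow\Phi\text{ in }\Lambda_s)\ge1-\delta.\tag{9}$$

**Steering.** Let $\mathbf P$ be a product measure on a finite subgraph of $\mathbb Z^d$ in which every lattice edge of $\Lambda_{4\ell}(z)$ has probability $p_c$. Let $O$ be disjoint from this box. We claim that
$$\mathbf P\big(O\leftrightarrow\Lambda_{2\ell}(z),\ O\nleftrightarrow\Lambda_{3\ell/2}(z)\big)\le7d\sqrt\delta.\tag{10}$$

Take $z=0$. For $0\le i\le d$, let $B_i$ be the centred rectangle with half-width $\ell+3iR$ in the first $i$ coordinates and $2\ell+3iR$ in the others. Then $B_0=\Lambda_{2\ell}$ and $B_d=\Lambda_{3\ell/2}$. For $i\ge1$, let $\Gamma_i$ be $B_i$ with every half-width reduced by $R$. Equivalently, $\Gamma_i$ is $B_{i-1}^{+2R}$ with its $i$th half-width reduced by $\ell$. All its half-widths are at least $\ell$.

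Given $y\in B_{i-1}^{+2R}$, choose signs $\sigma_j\in\{-1,1\}$ with $\sigma_jy_j\le0$. The piece
$$\{y+v:\ \sigma_iv_i=\ell,\ \ 0\le\sigma_jv_j\le\ell\text{ for }j\ne i\}$$
of $\partial\Lambda_\ell(y)$ lies in $\Gamma_i\setminus\Lambda_R(y)$, and $\Lambda_\ell(y)\subset\Lambda_{4\ell}$. By (9), Proposition 9 applies and gives $\mathbf P(O\leftrightarrow B_{i-1},\,O\nleftrightarrow B_i)\le7\sqrt\delta$. Summing over $i$ proves (10).

**Blocks.** Regard the quadrant $\mathbb Z_{\ge0}^2$ as a subset of $\mathbb Z^d$, with the coordinatewise order. For $v$ in the quadrant define
$$J_v=\Lambda_{5\ell}(10\ell v),\qquad X_v=\Lambda_{2\ell}(10\ell v),\qquad \Pi_v=\bigcup_{0\le u\le v}J_u .$$
Put $O=J_0$, and call $v$ *live* if $O\leftrightarrow X_v$ in $\Pi_v$.

Consider oriented edges $e=(v,v')$ with $v\ne0$ and $v'-v\in\{(1,0),(0,1)\}$. Call $e$ *bad* if, within $\Pi_{v'}$, the set $O$ is connected to $X_v$ but not to $X_{v'}$. If $v$ is live and $e$ is not bad, then $v'$ is live.

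Let $D_e$ be the union of the boxes $\Lambda_{4\ell}(z)$ with $z$ on the segment from $10\ell v$ to $10\ell v'$. It lies in $J_v\cup J_{v'}$ and meets no other block. Condition on all edges other than those of $D_e$. Apply (10) in $\Pi_{v'}$ at the centres
$$z_j=10\ell v+j\tfrac\ell2(v'-v),\qquad0\le j<20 .$$
Since $\Lambda_{3\ell/2}(z_j)\subset\Lambda_{2\ell}(z_{j+1})$, the conditional probability that $e$ is bad is at most $140d\sqrt\delta\le\varepsilon$.

Also, $v_*=(1,0)$ is live with probability at least $1-\delta$, by (9) with $s=5\ell$. Each of these two estimates involves a fixed finite number of random edges. We can therefore choose $p<p_c$ such that $P_p(v_*\text{ is live})\ge3/4$ and, for every $e$,
$$P_p(e\text{ is bad}\mid\text{all edges other than those of }D_e)\le2\varepsilon.\tag{11}$$

**Contours.** We claim that any $k$ distinct oriented edges are all bad with $P_p$-probability at most $(2\varepsilon)^{k/8}$.

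At least $k/8$ of them have a common direction and have tails in a common class modulo $2$. List these as $(v_i,v_i')$, in nondecreasing order of the coordinate sum of $v_i$. Let $j<i$. If $v_i\le v_j'$, then $v_i$ is one of $v_j'$, $v_j'-(1,0)$ and $v_j'-(0,1)$. This is impossible, because $v_i$ and $v_j$ are distinct and congruent modulo $2$. Hence $D_{(v_i,v_i')}$ is disjoint from $\Pi_{v_j'}$.

The badness of every earlier edge is thus determined by the edges outside $D_{(v_i,v_i')}$. Applying (11) successively, starting from the last edge, proves the claim.

Suppose that the set reachable from $v_*$ along oriented edges that are not bad is finite. Its outer boundary is a dual circuit around $v_*$, of some length $n\ge4$. Exactly $n/2$ edges of the circuit cross oriented edges pointing out of the set, and those are all bad. There are at most $n3^n$ such circuits. By (7), the reachable set is finite with probability at most $1/4$.

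So with $P_p$-probability at least $1/2$ there are infinitely many live sites. The finite set $O$ then meets an infinite cluster. This contradicts $p<p_c$ and proves (8). ∎

## 5. Proofs of Theorem 1 and Corollary 5

**Upper bounds.** By Lemma 6(a) and Theorem 3, $T(0,x)$ is dominated by a Poisson variable of mean $\lambda=C\log|x|$ when $|x|\ge2$. This bounds the mean. It also gives $P(T(0,x)\ge t)\le e^{2\lambda-t}$. With $t=2\lambda+(d+1)\log|x|$ this is summable over $x$, and Borel–Cantelli gives the almost sure bound.

**Lower bounds.** Put $m_k=2^{K^k}$ and $E_k=\{\Lambda_{m_k}\nleftrightarrow\partial\Lambda_{m_{k+1}}\}$. The event $E_k$ depends only on edges of $\Lambda_{m_{k+1}}$ that are not edges of $\Lambda_{m_k}$. So the $E_k$ are independent, and $P(E_k)\ge c$ by Theorem 4.

If $E_k$ occurs and $m_{k+1}\le n$, every path from $0$ to $\partial\Lambda_n$ uses a closed edge from that edge set. Therefore
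$$T(0,\partial\Lambda_n)\ge\sum_{k:\,m_{k+1}\le n}\mathbf 1_{E_k}.$$
The sum has $\log_K\log n+O(1)$ terms. Taking expectations, or applying the strong law of large numbers, completes the proof of Theorem 1.

**The corollary.** If $0\leftrightarrow\partial\Lambda_n$, every term of this sum vanishes. That has probability at most $C(\log n)^{-c}$. Coupling the parameters $p$ and $p_c$ in $\Lambda_n$ then gives
$$\theta(p)\le C(\log n)^{-c}+Cn^d(p-p_c).$$
Take $n=\lceil(p-p_c)^{-1/(2d)}\rceil$. ∎

## 6. High dimensions

Let $d\ge11$. For a finite measure $\mu$ put
$$G(x,y)=(1+|x-y|)^{4-d},\qquad \mathcal E(\mu)=\sum_{x,y}\mu(x)\mu(y)G(x,y).$$
Second-moment estimates with this energy are a known tool for hitting probabilities; see for example [AS, CCFK]. Here we iterate them along the chain of Lemma 7.

**Lemma 10.** Let $R\ge1$ and $8R\le|z-z'|\le12R$. For $x,x'\in\Lambda_R(z)$ and $y,y'\in\Lambda_R(z')$,
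$$\operatorname{Cov}(\mathbf 1_{x\leftrightarrow y},\mathbf 1_{x'\leftrightarrow y'})\le CR^{2-d}G(x,x')G(y,y').$$

*Proof.* By BK, the covariance is at most the probability that all four points are connected. By the tree-graph inequality, this is at most the sum, over the three pairings $\{s,s'\},\{t,t'\}$ of the four points, of
$$\sum_{u,v}\tau(s,u)\tau(s',u)\tau(u,v)\tau(v,t)\tau(v,t').$$
From (I4) we have the standard convolution bounds $\tau*\tau\le CG$ and $(\tau*\tau*\tau)(s,t)\le C(1+|s-t|)^{6-d}$. Both $G(x,x')$ and $G(y,y')$ are at least $cR^{4-d}$, so
$$\Delta:=R^{6-2d}\big(G(x,x')+G(y,y')\big)\le CR^{2-d}G(x,x')G(y,y').$$

Consider the pairing $\{x,x'\},\{y,y'\}$. Terms with $|u-v|\ge R$ contribute at most $CR^{2-d}G(x,x')G(y,y')$. If $|u-v|<R$, then either $u$ is at distance at least $R$ from $\Lambda_R(z)$, or $v$ is at distance at least $R$ from $\Lambda_R(z')$. The corresponding two factors have product at most $CR^{4-2d}$. Since $\sum_{|w|<R}\tau(0,w)\le CR^2$, these terms contribute at most $C\Delta$.

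For the pairing $\{x,y\},\{x',y'\}$, use
$$\tau(x,u)\tau(y,u)\le CR^{2-d}\big(\tau(x,u)+\tau(y,u)\big),$$
and the analogous bound at $v$. The sum is at most
$$CR^{4-2d}\big((1+|x-x'|)^{6-d}+(1+|y-y'|)^{6-d}+R^{6-d}\big)\le C\Delta .$$
The third pairing is the same with $y$ and $y'$ exchanged. ∎

Call a set $A$ *$(R,z,\beta)$-spread* if $A\cap\Lambda_R(z)$ carries a probability measure $\mu$ with $\mathcal E(\mu)\le\beta$. Such a set has at least $1/\beta$ points, because $\mathcal E(\mu)\ge\sum_x\mu(x)^2$.

**Lemma 11.** Let $A$ be a deterministic $(R,z,\beta)$-spread set, and let $8R\le|z-z'|\le12R$.

(a) For $L\ge1$, the set $\mathcal C(A)$ is $\big(R,z',L(R^{4-d}+\beta R^{-2})\big)$-spread with probability at least $1-C(\beta R^2+1/L)$.

(b) If $A'$ is a deterministic $(R,z',\beta)$-spread set, then $P(A\nleftrightarrow A')\le C\beta^2R^{d-2}$.

*Proof.* (a) Define $\nu(y)=\sum_x\mu(x)\mathbf 1_{x\leftrightarrow y}$ for $y\in\Lambda_R(z')$. This measure is supported on $\mathcal C(A)$. Summing over $y,y'\in\Lambda_R(z')$, and using $d>8$ for the second bound,
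$$\sum G(y,y')\le CR^{d+4},\qquad\sum G(y,y')^2\le CR^d .$$
Write $|\nu|$ for the total mass. By (I4) and Lemma 10,
$$E|\nu|\ge cR^2,\qquad\operatorname{Var}|\nu|\le C\beta R^6,\qquad E\,\mathcal E(\nu)\le C(R^{8-d}+\beta R^2).$$
By Chebyshev, $|\nu|\ge cR^2/2$ except with probability $C\beta R^2$. Now apply Markov's inequality to $\mathcal E(\nu)$, and use the measure $\nu/|\nu|$.

(b) Let $\mu'$ be the measure on $A'$. The variable $\sum_{x,y}\mu(x)\mu'(y)\mathbf 1_{x\leftrightarrow y}$ has mean at least $cR^{2-d}$ and variance at most $C\beta^2R^{2-d}$. Apply Chebyshev. ∎

**Proof of Theorem 2.** Use Lemma 7 with $A=\{0\}$. Fix a large integer $L$ and put $L_k=2^kL$. Constants $C_L$ may depend on $L$, while $C$ does not.

*Lower bounds.* For finite $A$, (I4) gives
$$P(|\mathcal C(A)|\ge t)\le t^{-1}\sum_{x\in A}E\min(|\mathcal C(x)|,t)\le C|A|t^{-1/2}.$$
Set $|W_{-1}|=1$. With probability at least $1-C/L$, we then have $|W_k|\le L_k^2|W_{k-1}|^2$ for every $k\ge0$. On this event,
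$$2^{-k}\log|W_k|\le\sum_{j\ge0}2^{1-j}\log L_j<\infty .$$
If $T(0,\partial\Lambda_n)\le k$, then $|W_k|>n$. So on the same event,
$$T(0,\partial\Lambda_n)\ge\log_2\log n-C_L\qquad\text{for all }n\ge2.\tag{12}$$
With $n=\lfloor|x|/3\rfloor$ we have $T(0,x)\ge T(0,\partial\Lambda_n)+T(x,\partial\Lambda_n(x))$. Since $L$ is arbitrary, this gives the lower half of the tightness statement.

*Growth.* Define
$$R_k=4L_k2^{2^k},\qquad\beta_k=\frac1{L_kR_k^2},\qquad z_0=0,\qquad z_{k+1}=z_k+10R_ke_1 .$$
Then $R_{k+1}=R_k^2/(2L_k)$, and so
$$L_k\big(R_k^{4-d}+\beta_kR_k^{-2}\big)\le2L_kR_k^{-4}=\beta_{k+1}.$$
Let $k_0=dR_0$. The set $W_{k_0}$ contains $\Lambda_{R_0}$, whose uniform measure has energy at most $CR_0^{4-d}\le\beta_0$.

Apply Lemma 11(a) successively, with parameter $L_k$ at step $k$. That step fails with probability at most $C/L_k$. Hence, with probability at least $1-C/L$,
$$W_{k_0+k}\text{ is }(R_k,z_k,\beta_k)\text{-spread for every }k\ge0.\tag{13}$$
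On this event $|W_{k_0+k}|\ge2^{2^k}$. This connected set meets $\partial\Lambda_n$ once $2^{2^k}>|\Lambda_n|$. Thus $T(0,\partial\Lambda_n)\le\log_2\log n+C_L$ for all $n\ge2$. Combining this with (12) and letting $L\to\infty$ proves the almost sure statement.

*Joining two points.* By Lemma 7, $P(T(0,x)\le j)$ is the probability that there are vertices $s_0,t_0,\dots,s_j,t_j$ with
$$s_0=0,\qquad t_j=x,\qquad s_i\leftrightarrow t_i\text{ in }\omega_i,\qquad s_{i+1}\in\overline{\{t_i\}} .$$
This description is symmetric under reversal. We may therefore grow one chain from $0$ using $\omega_0,\omega_1,\dots$, grow an independent chain from $x$ using $\omega_j,\omega_{j-1},\dots$, and join them in one remaining configuration.

Let $k$ be least with $R:=R_k\ge|x|$. Then $k\le\log_2\log|x|+2$ and $R\ge8L$. Run both chains to time $k_0+k$ as in (13), translating the centres by $x$ for the second chain.

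Then keep applying Lemma 11(a), now with fixed radius $R$ and parameter $L$, moving the centre by $10Re_1$ each time. By induction, the energy bound after $i$ further steps is at most
$$2LR^{4-d}+R^{-i}\beta_k\le\frac2{LR^2}.$$
Each further step therefore fails with probability at most $C/L$. For $i\ge d$ the energy bound is at most $3LR^{4-d}$.

Make $d$ further steps in the first chain and $d+1$ in the second. The final centres differ by $x+10Re_1$, whose norm lies in $[9R,11R]$. By Lemma 11(b), the remaining configuration joins the two sets except with probability $CL^2R^{6-d}\le C/L$. Therefore
$$P\big(T(0,x)\le2\log_2\log|x|+C_L\big)\ge1-C/L .$$
This is the upper half of the tightness statement. ∎

**Remark.** Since $0\in\overline{W_i}$, Lemma 7 gives $P(T(0,x)>i+k+1)\le P(T(0,x)>i)\,P(T(0,x)>k)$. Hence $ET(0,x)\le(k+1)/P(T(0,x)\le k)$. Theorem 2 then gives $ET(0,x)\le C\log\log|x|$ for $d\ge11$ and large $|x|$. So the lower bound of Theorem 1 is attained in expectation as well.
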